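\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{No change of time and metric makes Brownian motion on the Sierpi\'nski carpet Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no time change of Brownian motion on the Sierpi\'nski carpet satisfies volume doubling and two-sided Gaussian heat kernel bounds, in any metric that induces the topology. In particular, its conformal walk dimension is not attained. This settles a case of the attainment problem left open by Kajino and Murugan. The result holds for all planar generalized Sierpi\'nski carpets and for all carpets of base three in every dimension, including the Menger sponge. The main tool is the scale-invariant boundary Harnack principle on the carpet.
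\end{abstract}

\section*{Introduction}

The harmonic functions of a diffusion do not change when the diffusion is run with a different clock, or when distances are measured in a different metric. Its heat kernel does. One may therefore try to study potential theory on a fractal by choosing a measure and a metric for which the heat kernel is Gaussian.

The boundary Harnack principle shows what is at stake. Gyrya and Saloff-Coste \cite{GS} proved it on inner uniform domains under Gaussian bounds, that is, for the space-time scaling $\Psi(r)=r^2$. Lierl \cite{L15} proved it for general $\Psi$ in order to include fractals; see also \cite{BM19}. Are the fractals in this larger class just Gaussian spaces with a different parametrization?

For the Sierpi\'nski gasket the answer is yes, by a theorem of Kigami \cite{Kig}; see also \cite{K12}. Building on \cite{BM18}, Kajino and Murugan \cite{KM23} proved that it is always nearly yes. If a doubling space satisfies the elliptic Harnack inequality, then for every $\beta>2$ a time change and a quasisymmetric change of metric produce the scaling $r^\beta$. The infimum of the possible exponents, called the \emph{conformal walk dimension}, thus equals $2$. Their \emph{attainment problem} asks when $\beta=2$ is possible. They showed that it is impossible for the Vicsek set and for the gaskets of dimension at least three, which are finitely ramified. For carpets they reduced the problem to a question on energy measures of harmonic functions, and left it open. The problem is modelled on the attainment problem for the Ahlfors regular conformal dimension, which is non-linear and is not treated here; see \cite{MS,AE}.

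Our main result solves the attainment problem for the classical carpets. It does not assume that the new metric is quasisymmetric, and it allows any scaling function.

\begin{theorem}\label{thm:intro}
Let $K\subset\R^N$ be a generalized Sierpi\'nski carpet of base $\ell$, where $N=2$ or $\ell=3$. Let $\theta$ be a metric that induces the topology of $K$. Suppose that a time change of Brownian motion on $K$ satisfies volume doubling \emph{(VD)} and the heat kernel estimates \emph{w-HKE($\Psi$)} with respect to $\theta$. Then there are $\beta>2$ and $c>0$ such that
\begin{equation}\label{eq:main}
\frac{\Psi(R)}{\Psi(r)}\ge c\Big(\frac Rr\Big)^{\beta},\qquad 0<r\le R\le\diam_\theta K.
\end{equation}
In particular, the Gaussian scaling $\Psi(r)=r^2$ does not occur.
\end{theorem}

For example, the theorem applies to the standard carpet, to the Menger sponge, and to the carpet in $\R^N$ obtained by removing the central one of $3^N$ cubes. Theorem \ref{thm:main} covers further carpets of odd base. We do not settle the problem for all generalized carpets with $N\ge3$.

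Here is the idea. Gaussian bounds would produce a harmonic function $h$ whose oscillations on cells behave like diameters in a metric. By the triangle inequality, the oscillations along an edge of a cell could not have a small sum. We show that $h$, or a blow-up of $h$, has a point $z$ on a grid hyperplane such that $h\le h(z)$ on one side. At such a point the boundary Harnack principle forces $h$ to be asymptotically constant on the hyperplane. Because of the holes, a harmonic function that vanishes on a face decays faster than linearly there, at least on average. The sum of the oscillations along an edge is then small after all.

Section \ref{sec:carpets} recalls carpets and their Dirichlet forms. In Section \ref{sec:hyp} we state the hypotheses on the new metric and measure, and show that quasisymmetry is automatic. Section \ref{sec:face} contains the boundary estimates at a face. The main theorem is proved in Section \ref{sec:main}, and Section \ref{sec:appl} gives two applications.

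\section{Carpets and harmonic functions}\label{sec:carpets}

\subsection{Generalized Sierpi\'nski carpets}

Fix $N\ge2$, $\ell\ge3$ and $S\subsetneq\{0,\dots,\ell-1\}^N$. Let $T_i(x)=(x+i)/\ell$ and $K_1=\bigcup_{i\in S}T_i([0,1]^N)$. The non-empty compact set $K=\bigcup_{i\in S}T_i(K)$ is a \emph{generalized Sierpi\'nski carpet} \cite{BB,BBKT} if the following hold.
\begin{enumerate}
\item (Symmetry) $K_1$ is invariant under the isometries of $[0,1]^N$.
\item (Connectedness) The interior of $K_1$ is connected.
\item (Non-diagonality) If a cube $B$ consists of $2^N$ cubes of a grid $\ell^{-n}\Z^N$, then the interior of $K_1\cap B$ is connected or empty.
\item (Borders) $K_1$ contains the edges of $[0,1]^N$.
\end{enumerate}

An \emph{$n$-cell} is a set $Q=T_Q(K)$, where $T_Q$ is a composition of $n$ maps $T_i$, $i\in S$. We write $|Q|=n$. The vertices, edges and faces of $Q$ are those of the cube $T_Q([0,1]^N)$. A cell is the intersection of $K$ with its cube, and it contains its edges. The \emph{children} of $Q$ are the $(n+1)$-cells in $Q$, and $Q^*$ is the union of the $n$-cells that meet $Q$. By non-diagonality, two $n$-cells that meet are joined by a chain of at most $2^N$ $n$-cells in which consecutive cells share a face.

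We write $B(x,r)$ for Euclidean balls in $K$, and set
\[ K^\circ=K\cap(0,1)^N,\quad F=K\cap\{x_1=0\},\quad F'=K\cap\{x_1=1\},\quad a_Q=T_Q(1,0,\dots,0). \]
The letters $c,C$ denote positive constants that may change from line to line, and $A\asymp B$ means $cB\le A\le CB$.

\begin{definition}
The \emph{layers} of $S$ are the sets $S_j=\{i\in\{0,\dots,\ell-1\}^{N-1}:(j,i)\in S\}$. We call $K$ \emph{monotone} if $\ell=2q+1$ is odd and $S_0\supset S_1\supset\dots\supset S_q$.
\end{definition}

For a monotone carpet $S_0\ne S_q$, since otherwise symmetry would force $S$ to be the full cube. Every carpet with $\ell=3$ is monotone. Indeed, by symmetry, whether $i\in S$ depends only on the number of coordinates of $i$ that equal $1$. By connectedness the allowed numbers form an interval $\{0,\dots,k\}$.

\begin{lemma}\label{lem:paths}
\emph{(i)} Each point $x$ of an $n$-cell $Q$ is joined to $a_Q$ by a path in $Q$ of length at most $C\ell^{-n}$ whose first coordinate, at arc length $t$ from $x$, is at least $c\max\{t,x_1\}$.

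\emph{(ii)} Any $x,y\in K$ are joined by a path in $K$ of length at most $C|x-y|$ whose first coordinate is at least $c$ times the arc length to the nearer endpoint.
\end{lemma}

\begin{proof}
By connectedness, any two vertices of $1$-cells that are not in $F$ are joined along edges of $1$-cells within $\{x_1\ge1/\ell\}$. Choose nested $k$-cells $Q_k\ni x$, with $Q_n=Q$. After scaling, $a_{Q_{k+1}}$ is joined to $a_{Q_k}$ within $Q_k\cap\{x_1\ge\ell^{-k-1}\}$ by a path of length at most $C\ell^{-k}$. Concatenate these paths for $k\ge n$. The first coordinate is at least $ct$ and at least $x_1-t$, which proves (i).

For (ii), choose nested cells for $x$ and for $y$, and let $n$ be the last level at which they meet. Then $|x-y|\ge\ell^{-n-1}$. The two $n$-cells share a vertex outside $F$, so their points $a_Q$ are joined along their edges within $\{x_1\ge\ell^{-n}\}$. Now use (i).
\end{proof}

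\subsection{The Dirichlet form}

Let $m$ be the normalized Hausdorff measure on $K$. Let $(\e,\F)$ be the strongly local regular Dirichlet form on $L^2(K,m)$ of Brownian motion on $K$ \cite{BB,KZ,BBKT}. Put $\C=\F\cap C(K)$ and $\e(u)=\e(u,u)$. There is a constant $\rho>0$ for which the following hold; see \cite{BB,BBKT,Hin}, or the summary in \cite[Section 6]{KM23}.
\begin{enumerate}
\item[(E1)] A function $u\in C(K)$ is in $\C$ if and only if $u\circ T_i\in\C$ for all $i\in S$. In that case $\e(u)=\rho\sum_{i\in S}\e(u\circ T_i)$.
\item[(E2)] $\C$ and $\e$ are invariant under the isometries of $[0,1]^N$.
\item[(E3)] VD and w-HKE($r^{d_w}$), defined in Section \ref{sec:hyp}, hold in the Euclidean metric, where $\ell^{d_w}=\rho\,\#S$.
\end{enumerate}
We write $\e_Q(u)=\rho^{|Q|}\e(u\circ T_Q)$. By (E1), this quantity is additive over the children of $Q$, and the energy measure satisfies
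\begin{equation}\label{eq:Gamma}
\Gamma(u)=\rho^n\sum_{|Q|=n}(T_Q)_*\Gamma(u\circ T_Q).
\end{equation}
If $u_n\in\C$ have bounded energy and converge uniformly to $u$, then $u\in\C$ and the convergence is weak in $\F$. In particular $\e_Q(u)\le\liminf\e_Q(u_n)$.

A function $h$ on an open set $U\subset K$ is \emph{harmonic} if it agrees near each compact subset of $U$ with a function of $\C$, and $\e(h,\psi)=0$ for all $\psi\in\C$ with compact support in $U$. Sub- and superharmonic functions are defined in the usual way. By (E1) and (E2), similarities that carry cells to cells preserve harmonicity.

We use the standard consequences of (E3), for which see \cite{BB} and \cite[Sections 2 and 3]{L15}. They are the Poincar\'e inequality, the elliptic Harnack inequality EHI, the H\"older estimate for harmonic functions, the comparison principle, and the strong minimum principle for superharmonic functions. A locally bounded sequence of harmonic functions has a subsequence that converges locally uniformly to a harmonic function. At small scales $r\asymp\ell^{-n}$, annuli of fixed ratio have capacity comparable to $\rho^n$, and the Green function of $B(x,2r)$ is at least $c\rho^{-n}$ on $B(x,r)\times B(x,r)$.

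For $s\in\ell^{-n}\Z$ define, as in \cite{BBKT}, the \emph{folding map}
\[ \pi_{n,s}(x)=\big(\langle\ell^n(x_1-s)\rangle,\langle\ell^nx_2\rangle,\dots,\langle\ell^nx_N\rangle\big),\qquad\langle t\rangle=\dist(t,2\Z). \]
It is continuous and maps each $n$-cell onto $K$ by a similarity. Hence $u\circ\pi_{n,s}\in\C$ for all $u\in\C$.

\section{Geometric hypotheses on the new metric and measure}\label{sec:hyp}

\begin{definition}
A \emph{reparametrization} consists of a metric $\theta$ inducing the topology of $K$, a Radon measure $\mu$ of full support, and a strongly local regular Dirichlet form $(\e',\F')$ on $L^2(K,\mu)$ such that $\F'\cap C(K)=\C$ and $\e'=\e$ on $\C$.
\end{definition}

Every time change by a smooth Radon measure of full quasi-support gives such a form; see \cite[Section 6.2]{FOT} and \cite[Section 2]{KM23}. These are the time changes meant in Theorem \ref{thm:intro}.

Let $\Psi$ be an increasing homeomorphism of $[0,\infty)$ with $c(R/r)^{\beta_1}\le\Psi(R)/\Psi(r)\le C(R/r)^{\beta_2}$ for $0<r\le R$, where $1<\beta_1\le\beta_2$. Put $V(x,r)=\mu(B_\theta(x,r))$.

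\begin{definition}
A reparametrization satisfies VD if $V(x,2r)\le CV(x,r)$ for all $x$ and $r$. It satisfies w-HKE($\Psi$) if it has a heat kernel with
\[ p(t,x,y)\le\frac{C}{V(x,\Psi^{-1}(t))}\exp\Big(-c\Big(\frac{\Psi(\theta(x,y))}{t}\Big)^{\frac1{\beta_2-1}}\Big), \]
and with $p(t,x,y)\ge c/V(x,\Psi^{-1}(t))$ whenever $\theta(x,y)\le c\Psi^{-1}(t)$.
\end{definition}

By \cite[Section 2]{L15}, these two conditions imply EHI for $\theta$-balls. They also imply that, for each $A>1$ and all small $r$, the capacity of $B_\theta(x,r)$ in $B_\theta(x,Ar)$ is comparable to $V(x,r)/\Psi(r)$.

A metric $\theta$ on $K$ is \emph{quasisymmetric} if $\theta(x,y)/\theta(x,z)\le\eta(|x-y|/|x-z|)$ for some homeomorphism $\eta$ of $[0,\infty)$ and all $x,y,z$ with $x\neq z$. Since $K$ is connected, we may take $\eta(t)=C\max\{t^\alpha,t^{1/\alpha}\}$ with $\alpha\in(0,1]$; see \cite[Chapter 11]{Hei}. Write $D(Q)=\diam_\theta Q$. If $|P|=|Q|+j$ with $j\ge0$ and $\dist(P,Q)\le\sqrt N\ell^{-|Q|}$, then
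\begin{equation}\label{eq:qs}
c\ell^{-j/\alpha}D(Q)\le D(P)\le C\ell^{-j\alpha}D(Q),\qquad\diam_\theta(P\cup Q)\le CD(Q).
\end{equation}
Moreover, distinct vertices of $Q$ have $\theta$-distance at least $cD(Q)$.

\begin{proposition}\label{prop:qs}
Suppose $\rho\ne1$. If a reparametrization satisfies \emph{VD} and \emph{w-HKE($\Psi$)}, then $\theta$ is quasisymmetric.
\end{proposition}

\begin{proof}
We first find, for each $z\in K$, a positive harmonic function $u_z$ on $B(z,\frac1{10})\setminus\{z\}$ with the following property, uniformly in $z$. For each $A>1$ there is $H$ such that
\begin{equation}\label{eq:uz}
0<H|x-z|\le|y-z|\le1/H\quad\Longrightarrow\quad u_z(x)/u_z(y)\notin[1/A,A].
\end{equation}
Let $\gamma=\log\rho/\log\ell$. If $\rho<1$, take the Green function of $B(z,\frac1{10})$ with pole $z$. By (E3) it is comparable to $|x-z|^\gamma$ near $z$.

If $\rho>1$, then (E3) gives $G_{B(z,2r)}(x,z)\asymp r^\gamma$ for $|x-z|\le r$, including $x=z$. So Brownian motion started at such $x$ hits $z$ before leaving $B(z,2r)$ with probability at least $c$. Fix $z'$ with $|z-z'|\ge\frac12$, and let $u_z$ be the probability of hitting $z'$ before $z$. The maximum $M(r)$ of $u_z$ on the sphere $\{|x-z|=r\}$ satisfies $M(r)\le(1-c)M(2r)$. It is positive, since otherwise the zero set of $u_z$ would be open and closed.

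To get \eqref{eq:uz} from EHI, it remains to join any two points $y,y'$ of this sphere by a path of length at most $Cr$ that stays at distance $cr$ from $z$. Take the least $n$ with $\ell^{-n}\le r/(4\sqrt N)$. There is a chain of boundedly many $n$-cells from $y$ to $y'$ in which consecutive cells share a face. The graph formed by their edges remains connected when any one vertex is deleted. Delete the point of $\ell^{-n}\Z^N$ nearest to $z$. The remaining edges have distance at least $\ell^{-n}/2$ from $z$, and Lemma \ref{lem:paths}(i) joins $y$ and $y'$ to them. This proves \eqref{eq:uz}.

Now apply EHI for $\theta$-balls to $u_z$ on $B_\theta(x,\theta(x,z)/2)$. By \eqref{eq:uz}, there are $\delta,H$ such that $\theta(x,y)<\delta\theta(x,z)$ implies $|y-z|\le H|x-z|$, provided $\theta(x,z)$ is small. By compactness the proviso can be dropped after increasing $H$. Thus
\begin{equation}\label{eq:weak}
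|x-y|>(H+1)|x-z|\quad\Longrightarrow\quad\theta(x,z)\le\delta^{-1}\theta(x,y).
\end{equation}
Suppose $0<|x-z|\le|x-y|$. By Lemma \ref{lem:paths}(ii) there are points $x=z_0,\dots,z_k=z$, with $k$ bounded, whose steps are shorter than $|x-y|/(2H+2)$. One of $x,y$ has distance at least $|x-y|/2$ from $z_i$. So \eqref{eq:weak} gives $\theta(z_i,z_{i+1})\le\delta^{-1}(\theta(z_i,x)+\theta(x,y))$, and by induction $\theta(x,z)\le C\theta(x,y)$. The identity map is therefore weakly quasisymmetric. Both metrics are doubling and $K$ is connected, so it is quasisymmetric by \cite[Theorem 10.19]{Hei}.
\end{proof}

A positive function on the set of cells is \emph{additive} if its value at each cell is the sum of its values at the children.

\begin{lemma}\label{lem:mass}
Suppose a reparametrization satisfies \emph{VD} and \emph{w-HKE($\Psi$)}, and $\theta$ is quasisymmetric. Then there is an additive function $\nu$ with $\nu(Q)\asymp\rho^{|Q|}\Psi(D(Q))$.
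\end{lemma}

\begin{proof}
The capacity of a compact set in an open set is an infimum over $\C$, so it is the same for both forms. Let $Q$ be a small $n$-cell and $x\in Q$. By quasisymmetry, a Euclidean annulus about $x$ at scale $\ell^{-n}$ lies between the two spheres of a $\theta$-annulus at scale $D(Q)$ of bounded ratio, and conversely. The two capacity estimates give $V(x,D(Q))/\Psi(D(Q))\asymp\rho^n$.

The set $T_Q(K^\circ)$ contains a $\theta$-ball of radius $cD(Q)$. By VD, both $\mu(T_Q(K^\circ))$ and $\mu(Q)$ are comparable to $V(x,D(Q))$. Order the $n$-cells lexicographically, and let $\nu(Q)$ be the $\mu$-measure of the part of $Q$ that lies in no earlier $n$-cell.
\end{proof}

\section{The complement of a face and boundary estimates}\label{sec:face}

In this section only the Euclidean metric is used.

\subsection{Inner uniformity}

By Lemma \ref{lem:paths}(ii), the geodesic metric of $K$ and the inner metric of $\Omega=K\setminus F$ are both comparable to the Euclidean metric. The same lemma shows that $\Omega$ is inner uniform, with completion $K$. For the standard carpet this example appears in \cite{L22}. Let $\F^0(\Omega)$ be the space of functions in $\F$ that vanish quasi-everywhere on $F$. The main theorem of \cite{L15} then gives the following.

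\begin{theorem}[Lierl]\label{thm:BHP}
There are $A_0,A_1,r_0$ such that, if $\xi\in F$, $r<r_0$, and $u,v\in\F^0(\Omega)$ are non-negative and harmonic on $B(\xi,A_0r)\setminus F$, then
\[ u(x)v(x')\le A_1u(x')v(x),\qquad x,x'\in B(\xi,r)\setminus F. \]
\end{theorem}

\subsection{The potential between opposite faces}

Let $\varphi(x)$ be the probability that Brownian motion started at $x$ hits $F'$ before $F$. The next lemma is known, and we include a short proof.

\begin{lemma}
We have $\varphi\in\C$, with $\varphi=0$ on $F$, $\varphi=1$ on $F'$, and $0<\varphi<1$ elsewhere.
\end{lemma}

\begin{proof}
Let $g\in\C$ vanish on $F$. Apply the Poincar\'e inequality to the function that equals $g\circ\pi_{1,1-1/\ell}$ for $x_1\ge1-1/\ell$ and is zero elsewhere. This gives $\int g^2dm\le C\e(g)$.

Let $Q$ be a small $n$-cell containing $\xi\in F$, and let $r=2\sqrt N\ell^{-n}$. Suppose $u\in\C$ equals $1$ on $Q\cap F$ and is supported in $B(\xi,2r)$. The mean of $(1-u)^2$ over $Q$ is at most $C\rho^{-n}\e(u)$ by the inequality above. So is the mean of $u^2$, by the Poincar\'e inequality on $B(\xi,4r)$. Hence $Q\cap F$ has capacity at least $c\rho^n$ in $B(\xi,2r)$. By the lower bound for the Green function, Brownian motion started in $B(\xi,r)$ hits $F$ before leaving $B(\xi,2r)$ with probability at least $c$.

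Iterating over the scales shows that $\varphi$ tends to $0$ at $F$, and likewise to $1$ at $F'$. It is an equilibrium potential, so it is in $\F$ and harmonic off $F\cup F'$. The strict inequalities follow from EHI, because $K\setminus F$ and $K\setminus F'$ are connected.
\end{proof}

The function $\varphi$ is the unique minimizer of $\e$ with its values on $F\cup F'$. So it is invariant under the symmetries that preserve $F$, and $\varphi(1-x_1,x')=1-\varphi(x_1,x')$. If $g\in\C$ vanishes on $F$ and $g\ge0$ on $F'$, then $\e(\varphi,g)\ge0$. It follows that $\lambda(g(1,\cdot)):=\e(\varphi,\varphi g)$ is a well-defined positive linear functional of the trace of $g\in\C$ on $F'$. By symmetry,
\begin{equation}\label{eq:flux}
\e(\varphi,g)=\lambda(g(1,\cdot))-\lambda(g(0,\cdot)),\qquad\lambda(1)=\e(\varphi)>0.
\end{equation}

The function $\varphi\circ\pi_{n,0}$ is harmonic on $\{0<x_1<\ell^{-n}\}$. It equals $\varphi\circ T_Q^{-1}$ on each $n$-cell $Q$ that meets $F$. Let $\tau<1$ be the maximum of $\varphi$ on $\{x_1=1/\ell\}$. By comparison, $\varphi\le\tau\,\varphi\circ\pi_{1,0}$ for $x_1\le1/\ell$. By induction,
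\begin{equation}\label{eq:tau}
\varphi\circ T_Q\le\tau^{|Q|}\varphi\qquad\text{for every cell $Q$ that meets $F$.}
\end{equation}

We also use $\varphi$ to construct cutoff functions. Let $\varphi^{(i)}$ be the analogue of $\varphi$ in the $i$-th coordinate direction. For a function $g$ on the vertices of the $n$-cells, define $I_ng$ on each $n$-cell $Q$ by
\[ (I_ng)\circ T_Q=\sum_{b\in\{0,1\}^N}g(T_Qb)\prod_{i:\,b_i=1}\varphi^{(i)}\prod_{i:\,b_i=0}(1-\varphi^{(i)}). \]
The symmetries of $\varphi$ make $I_ng$ continuous, so $I_ng\in\C$. On $Q$ it is a convex combination of the values of $g$ at the vertices of $Q$. If these values differ by at most $t$, then $\e_Q(I_ng)\le C\rho^nt^2$. In particular, $\chi_Q:=I_{|Q|}\mathbf 1_Q$ equals $1$ on $Q$, is supported in $Q^*$, and has energy at most $C\rho^{|Q|}$.

The following are the shorting and cutting bounds of \cite{BB}. We need the second one with strict inequality.

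\begin{lemma}\label{lem:rho}
If $N=2$, then $\rho>1$. If $K$ is monotone, then $\rho\,\#S_q<\ell$.
\end{lemma}

\begin{proof}
For $0=t_0<\dots<t_\ell=1$, define $u\in\C$ by $u\circ T_{(j,i)}=t_j+(t_{j+1}-t_j)\varphi$. Then $\e(\varphi)\le\e(u)=\rho\,\e(\varphi)\sum_j\#S_j(t_{j+1}-t_j)^2$. Optimizing gives $\rho\ge\sum_j1/\#S_j$, which exceeds $1$ if $N=2$.

Let $K$ be monotone and $i\in S_q$. Then $(j,i)\in S$ for all $j$. By \eqref{eq:flux}, the sum $\sum_j\e(\varphi,\varphi\circ T_{(j,i)})$ telescopes to $\e(\varphi)$. By Cauchy--Schwarz, $\sum_j\e(\varphi\circ T_{(j,i)})\ge\e(\varphi)/\ell$. For $i\in S_0\setminus S_q$, the function $\varphi\circ T_{(0,i)}$ is not constant. So (E1) gives $\e(\varphi)>\rho\,\#S_q\,\e(\varphi)/\ell$.
\end{proof}

\subsection{A Hopf lemma}

For $\xi\in F$, choose nested $k$-cells $Q_k\ni\xi$ and put
\[ a_k=a_{Q_k},\qquad p_k=\varphi(a_k),\qquad B_k=B(\xi,2\sqrt N\ell^{-k}). \]
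By Lemma \ref{lem:paths}(i) and EHI, every non-negative harmonic function $g$ on $B_k\setminus F$ satisfies
\begin{equation}\label{eq:chain}
C_j^{-1}g(a_k)\le g\le C_j\,g(a_k)\qquad\text{on }Q_k\cap\{x_1\ge\ell^{-k-j}\}.
\end{equation}
In particular, $p_k\asymp p_{k+1}$.

\begin{lemma}\label{lem:hopf}
There are $C$ and $j_0$ such that the following hold for all large $k$, uniformly in $\xi$.
\begin{enumerate}
\item[\emph{(a)}] $\varphi\le Cp_k$ on $B_k$.
\item[\emph{(b)}] If $g\ge0$ is harmonic on $B_k\setminus F$, then $g\ge C^{-1}g(a_k)\varphi/p_k$ on $B_{k+j_0}\setminus F$.
\item[\emph{(c)}] $\varphi\circ T_{Q_k}\le Cp_k\varphi$ on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j_0$ with $4\sqrt NA_0\ell^{-j_0}\le1$. Let $E$ be the closed ball about $a_k$ of radius $\epsilon\ell^{-k}$, where $\epsilon$ is a small constant. Let $e$ be the probability of hitting $E$ before leaving $B_k\setminus F$. Then $e\in\F^0(\Omega)$, and $e$ is harmonic on $B(\xi,\ell^{-k}/2)\setminus F$. Brownian motion follows a bounded chain of balls along the path of Lemma \ref{lem:paths}(i) with probability bounded below, so $e(a_{k+j_0})\ge c$. Theorem \ref{thm:BHP} gives
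\[ e\ge c\,\varphi/p_{k+j_0}\qquad\text{on }B_{k+j_0}\setminus F. \]
Since $e\le1$, this proves (a). In (b), EHI gives $g\ge cg(a_k)$ on $E$. Hence $g\ge cg(a_k)e$, and (b) follows.

For (c), fix $j_1$ with $\ell^{j_1}\ge2\sqrt N$. Apply (b) at level $k-j_0$ to $g=\varphi\circ\pi_{k-j_0-j_1,0}$. The value $g(a_{k-j_0})$ is at least the minimum of $\varphi$ on $\{x_1=\ell^{-j_1}\}$, which is positive. So $\varphi\le Cp_kg$ on $Q_k$. Finally, $g\circ T_{Q_k}\le\varphi$ by \eqref{eq:tau}.
\end{proof}

The next proposition says that a harmonic function with a one-sided maximum on a grid hyperplane is asymptotically constant on that hyperplane. The monotone sequence $\lambda_k$ in the proof is a familiar device from free boundary problems; see \cite[Chapter 11]{CS}.

\begin{proposition}\label{prop:flat}
Let $s\in\ell^{-n}\Z$. Let $z$ be a point with $z_1=s$ that belongs to an $n$-cell contained in $\{x_1\ge s\}$. Suppose $h$ is harmonic in a neighborhood of $z$, is not constant on any cell there, and satisfies
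\[ h\le h(z)\qquad\text{on $K\cap\{x_1\ge s\}$ near $z$.} \]
Then there is $C$ with the following property. For each $\epsilon>0$ there is a similarity $T$ of $K$ onto an arbitrarily small cell containing $z$ such that
\[ 0\le h(z)-h\circ T\le C(\varphi+\epsilon)\osc_{T(K)}h\qquad\text{on }K. \]
\end{proposition}

\begin{proof}
Assume $h(z)=0$. Let $\pi=\pi_{n,s}$ and $\xi=\pi(z)\in F$. Let $\mathcal A^+$ and $\mathcal A^-$ be the sets of $n$-cells that contain $z$ and lie in $\{x_1\ge s\}$ and $\{x_1\le s\}$, respectively. Put $\iota_Q=(\pi|_Q)^{-1}$. On a small ball $B(\xi,r)$ define
\[ v=-\sum_{Q\in\mathcal A^+}h\circ\iota_Q,\qquad w=\sum_{Q\in\mathcal A^-}h^+\circ\iota_Q. \]
Each term $-h\circ\iota_Q$ of $v$ is non-negative, and $w=0$ on $F$.

Let $\psi\in\C$ have compact support in $B(\xi,r)\setminus F$. Let $\psi^\pm$ equal $\psi\circ\pi$ on the cells of $\mathcal A^\pm$ and zero elsewhere. If $r$ is small, every $n$-cell that meets $B(z,\ell^{-n}r)$ contains $z$. So $\psi^\pm$ is continuous and belongs to $\C$. By (E1) and (E2),
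\[ \rho^n\e(v,\psi)=-\e(h,\psi^+),\qquad\rho^n\e(w,\psi)=\e(h^+,\psi^-). \]
Thus $v$ is harmonic and $w$ is subharmonic on $B(\xi,r)\setminus F$.

Multiply $w$ by a cutoff function equal to $1$ on $B(\xi,r/2)$, and take the harmonic replacement in $B(\xi,r/2)\setminus F$. This gives a majorant of $w$ near $\xi$ that lies in $\F^0(\Omega)$. By Theorem \ref{thm:BHP}, $w\le C\varphi$ near $\xi$. By Lemma \ref{lem:hopf}(a), $h\le Cp_k$ on $B(z,2\sqrt N\ell^{-n-k})$ for large $k$. The non-negative harmonic function $Cp_k-h$ equals $Cp_k$ at $z$. We apply EHI and the H\"older estimate to it, and use $p_k\asymp p_{k+1}$ to adjust the radius. For some $\kappa>0$ we obtain
\begin{equation}\label{eq:holder}
v(x)\le Cp_k,\qquad|v(x)-v(y)|\le Cp_k(\ell^k|x-y|)^\kappa,\qquad x,y\in Q_k.
\end{equation}

Let $\lambda_k=\inf_{B_k\setminus F}v/\varphi$. This sequence is non-decreasing, and it is bounded because $v(a_k)\le Cp_k$. Also $v(a_k)>0$, since otherwise $h$ would vanish on a cell. By Lemma \ref{lem:hopf}(b), the limit of $\lambda_k$ is positive. The same lemma, applied to $g_k=v-\lambda_k\varphi$, gives
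\[ g_k(a_k)/p_k\le C(\lambda_{k+j_0}-\lambda_k)\longrightarrow0. \]
Fix $j$. By \eqref{eq:chain} and Lemma \ref{lem:hopf}(c), as $k\to\infty$,
\[ v\circ T_{Q_k}\le Cp_k\varphi+o(p_k)\qquad\text{on }K\cap\{x_1\ge\ell^{-j}\}. \]
Any other point of $K$ is within distance $\sqrt N\ell^{-j}$ of a point with $x_1=\ell^{-j}$, where $\varphi\le\tau^j$. So \eqref{eq:holder} yields
\[ v\circ T_{Q_k}\le Cp_k(\varphi+\tau^j+\ell^{-\kappa j})+o(p_k)\qquad\text{on }K, \]
with $C$ independent of $j$. Take $j$ large and then $k$ large, so that the right-hand side is at most $Cp_k(\varphi+\epsilon)$. Since $v(a_k)\ge\lambda_kp_k$, some $Q\in\mathcal A^+$ has $-h(\iota_Qa_k)\ge cp_k$. The map $T=\iota_Q\circ T_{Q_k}$ has the required property.
\end{proof}

\subsection{Decay along an edge}

Let $\mathcal R_n$ be the set of the $\ell^n$ $n$-cells along the edge $\{0\}\times[0,1]\times\{0\}^{N-2}$ of $F$. On the full cube the sum in the next lemma would equal $1$.

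\begin{lemma}\label{lem:decay}
If $N=2$ or $K$ is monotone, then $\sum_{Q\in\mathcal R_n}\max_Q\varphi\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $N=2$. Let $\psi$ equal $\varphi\circ\pi_{n,0}$ for $x_1\le\ell^{-n}$ and $1$ elsewhere. By \eqref{eq:flux},
\[ \e(\varphi)=\e(\varphi,\psi)=\rho^n\sum_{Q\in\mathcal R_n}\e(\varphi\circ T_Q,\varphi)\ge\rho^n\e(\varphi)\sum_{Q\in\mathcal R_n}\min_{T_Q(F')}\varphi. \]
By Lemma \ref{lem:hopf}(a) and \eqref{eq:chain}, $\max_Q\varphi\le C\min_{T_Q(F')}\varphi$. So the sum is at most $C\rho^{-n}$, and $\rho>1$.

Let $K$ be monotone. By \eqref{eq:tau}, it suffices to show that $\tau<1/\ell$. Define $\Lambda\in\C$ by $\Lambda\circ T_{(j,i)}=(j+\varphi)/\ell$, and let $U=K\cap\{0<x_1<\frac12\}$. Then $\Lambda=\varphi$ on $\partial U$. If $\psi\in\C$ is non-negative with compact support in $U$, then \eqref{eq:flux} gives
\[ \e(\Lambda,\psi)=\frac\rho\ell\sum_{j=0}^{q-1}\ \sum_{i\in S_j\setminus S_{j+1}}\lambda\big((\psi\circ T_{(j,i)})(1,\cdot)\big)\ge0. \]
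So $\Lambda-\varphi$ is superharmonic and non-negative on $U$.

The set $K\cap\{0<x_1\le q/\ell\}$ is connected. Indeed, each $1$-cell in these layers is joined along its row to layer $0$. The layer $S_0$ is the projection of $S$, so its cells are connected through faces, and each of them remains connected when $F$ is removed. Let $U_0$ be the component of $U$ that contains this set. Choose $\psi$ supported in $U_0$ and equal to $1$ on $\{1/\ell\le x_1\le q/\ell\}$. Then $\e(\Lambda,\psi)>0$, because $S_0\ne S_q$. So $\Lambda-\varphi$ does not vanish identically on $U_0$, and it is therefore positive there. Since $\Lambda=1/\ell$ on $\{x_1=1/\ell\}$, we get $\tau<1/\ell$.
\end{proof}

\section{Non-existence of Gaussian reparametrizations}\label{sec:main}

\subsection{Reduction to harmonic functions}

\begin{definition}
A \emph{Gaussian pair} consists of a quasisymmetric metric $\theta$ on $K$ and an additive function $\nu$ with $\nu(Q)\asymp\rho^{|Q|}D(Q)^2$.
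\end{definition}

\begin{theorem}\label{thm:pair}
If $N=2$ or $K$ is monotone, then there is no Gaussian pair.
\end{theorem}

This is proved in Section \ref{ssec:proof}. We first deduce the main result from it.

\begin{theorem}\label{thm:main}
Suppose that $N=2$ or $K$ is monotone. Consider a reparametrization that satisfies \emph{VD} and \emph{w-HKE($\Psi$)}. If $\rho=1$, assume also that $\theta$ is quasisymmetric. Then \eqref{eq:main} holds for some $\beta>2$.
\end{theorem}

Theorem \ref{thm:intro} is a special case. By Lemma \ref{lem:rho}, we have $\rho>1$ if $N=2$, and $\rho<3/2^{N-1}<1$ if $\ell=3$ and $N\ge3$.

\begin{lemma}\label{lem:approx}
Let $\theta$ be quasisymmetric, $x_0\in K$, $f=\theta(x_0,\cdot)$ and $0<t<D(K)$. Let $\mathcal P_t$ be the set of maximal cells $P$ with $D(P)\le t$. There is $f_t\in\C$ with $|f-f_t|\le Ct$ and $\e_P(f_t)\le C\rho^{|P|}t^2$ for all $P\in\mathcal P_t$.
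\end{lemma}

\begin{proof}
By \eqref{eq:qs}, the family $\mathcal P_t$ is finite, covers $K$, and has $D(P)\asymp t$. If $P,Q\in\mathcal P_t$ and $P$ meets $Q^*$, then \eqref{eq:qs} also shows that $\big||P|-|Q|\big|\le C$ and $\diam_\theta(P\cup Q)\le Ct$. Put
\[ f_t=\sum_{Q\in\mathcal P_t}f(a_Q)\chi_Q\Big/\sum_{Q\in\mathcal P_t}\chi_Q. \]
The denominator is at least $1$. On $P$, the function $f_t-f(a_P)$ is bounded by $Ct$. It is a $Ct$-Lipschitz function of boundedly many $\chi_Q$, each of energy at most $C\rho^{|P|}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:qs}, $\theta$ is quasisymmetric. Let $\nu$ be as in Lemma \ref{lem:mass}, and let $\omega(r)=\Psi(r)/r^2$. We first recall why
\begin{equation}\label{eq:omega}
\omega(t)\le C\omega(R),\qquad0<t\le R\le D(K);
\end{equation}
see also \cite{Mur}. Choose a cell $Q$ with $D(Q)\asymp R$. We may assume that $t/R$ is small. Apply Lemma \ref{lem:approx} with $x_0$ a vertex of $Q$. The values of $f_t$ on two subcells of $Q$ of bounded depth differ by at least $cR$. By the Poincar\'e inequality,
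\[ c\rho^{|Q|}R^2\le\e_Q(f_t)\le Ct^2\nu(Q)/\Psi(t)\le C\rho^{|Q|}\Psi(R)/\omega(t). \]
This is \eqref{eq:omega}.

If there is $A>1$ with $\omega(R/A)\le\omega(R)/2$ for all $R\le D(K)$, then \eqref{eq:main} follows by iteration. Otherwise, for each $i\ge2$ there is $R_i\le D(K)$ with $\omega(R_i/i)>\omega(R_i)/2$. By \eqref{eq:omega}, $\omega\asymp\omega(R_i)$ on $[R_i/i,R_i]$, uniformly in $i$. Choose cells $Q^i$ with $cR_i\le D(Q^i)\le R_i$, and set
\[ \theta_i(x,y)=\frac{\theta(T_{Q^i}x,T_{Q^i}y)}{D(Q^i)},\qquad\nu_i(P)=\frac{\nu(T_{Q^i}P)}{\nu(Q^i)}. \]
The metrics $\theta_i$ have diameter $1$ and a common distortion function. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a quasisymmetric metric. We may assume that $\nu_i(P)$ converges for each $P$. For fixed $P$ and large $i$ we have $\nu_i(P)\asymp\rho^{|P|}(\diam_{\theta_i}P)^2$, with constants independent of $P$. So the limit is a Gaussian pair, which contradicts Theorem \ref{thm:pair}.
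\end{proof}

\begin{definition}
A harmonic function $h$ on an open set $U$ is \emph{non-degenerate} if there is $c>0$ such that the following hold for all cells $Q\subset U$.
\begin{enumerate}
\item[(N1)] $\osc_Ph\ge c\osc_Qh>0$ for every cell $P\subset U$ that meets $Q$ and has $|P|-|Q|\in\{0,1\}$.
\item[(N2)] $\sum_P\osc_Ph\ge c\osc_Qh$ for every edge of $Q$ and every $n$. Here the sum is over the $\ell^n$ subcells of $Q$ of level $|Q|+n$ along that edge.
\end{enumerate}
\end{definition}

The next proposition is a version of the reduction of Kajino and Murugan \cite[Section 6]{KM23}, which uses the blow-up method of Hino \cite{Hin}. We prove the form that we need. The first step is Cheeger's argument \cite{Che} that Sobolev functions are asymptotically harmonic.

\begin{proposition}\label{prop:reduction}
If there is a Gaussian pair, then there are $h\in\C$ and an additive function $\nu'$ such that $h$ is harmonic and non-degenerate on $K^\circ$, and for all cells $Q$,
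\begin{equation}\label{eq:h}
\e_Q(h)\le C\nu'(Q),\qquad\nu'(Q)\asymp\rho^{|Q|}(\osc_Qh)^2.
\end{equation}
Moreover, $\Gamma(h)$ does not charge any hyperplane $\{x_i=t\}$.
\end{proposition}

\begin{proof}
Let $f=\theta(x_0,\cdot)$. Letting $t\to0$ in Lemma \ref{lem:approx} shows that $f\in\C$ and $\e_Q(f)\le C\nu(Q)$. Put
\[ \delta(Q)=\e_Q(f)-\inf_\psi\e_Q(f+\psi)=\sup_{\psi\ne0}\frac{\e(f,\psi)^2}{\e(\psi)}, \]
where $\psi\in\C$ has compact support in $T_Q(K^\circ)$. In each $n$-cell $Q$, choose $\psi$ that lowers the energy by at least $\delta(Q)/2$, and truncate $f+\psi$ to $[\min_Qf,\max_Qf]$. The resulting functions on $K$ belong to $\C$ and converge uniformly to $f$ as $n\to\infty$. By lower semicontinuity, $\sum_{|Q|=n}\delta(Q)\to0$.

Choose a random nested sequence of $n$-cells $Y_n$ with $\mathbb P(Y_n=Q)=\nu(Q)/\nu(K)$. Then $Z_n=\e_{Y_n}(f)/\nu(Y_n)$ is a bounded martingale with positive mean. So there is $c_0>0$ with $\mathbb P(Z_n\ge2c_0)\ge c_0$ for all $n$. For fixed $i$, both $\mathbb E|Z_{n+i}-Z_n|$ and $\mathbb E[\delta(Y_n)/\nu(Y_n)]$ tend to zero. Given $Y_n$, each of its subcells of depth $i$ has probability at least $c^i$, by \eqref{eq:qs}. Hence there is a cell $Q^i$ with
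\[ \delta(Q^i)\le\nu(Q^i)/i,\qquad\e_P(f)\ge c_0\nu(P) \]
for all subcells $P$ of depth $i$. By additivity the second inequality also holds at smaller depths.

Put $f_i=(f\circ T_{Q^i}-f(a_{Q^i}))/D(Q^i)$. Along a subsequence, for every cell $P$,
\[ D(T_{Q^i}P)/D(Q^i)\to D'(P),\qquad\nu(T_{Q^i}P)/\nu(Q^i)\to\nu'(P)\asymp\rho^{|P|}D'(P)^2. \]
By \eqref{eq:qs}, $D'(P)>0$ and the $f_i$ are equicontinuous, so we may assume that $f_i\to h$ uniformly. Then $h\in\C$, $\osc_Ph\le D'(P)$ and $\e_P(h)\le C\nu'(P)$. For $\psi$ with compact support in $K^\circ$ we have $\e(f_i,\psi)^2\le C\e(\psi)/i$. So $h$ is harmonic on $K^\circ$.

Given $P$, let $P'$ be its subcell of depth two with cube $T_P([\ell^{-1}-\ell^{-2},\ell^{-1}]^N)$. Then $\chi_{P'}$ is supported in $T_P(K^\circ)$. Testing $f_i$ against $\psi=\chi_{P'}\cdot(f_i-f_i(a_P))$ gives
\[ \e_{P'}(f_i)\le\int\chi_{P'}\,d\Gamma(f_i)\le o(1)+(\osc_Pf_i)\,\e_P(f_i)^{1/2}\e(\chi_{P'})^{1/2}. \]
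In the limit, $c\rho^{|P|}D'(P)^2\le C\rho^{|P|}D'(P)\osc_Ph$. Thus $\osc_Ph\asymp D'(P)$, and \eqref{eq:h} follows. Property (N1) follows from \eqref{eq:qs}. Property (N2) follows from the triangle inequality for $\theta$ between the endpoints of an edge.

Finally, every cell has a child that misses a given hyperplane $\{x_i=t\}$, and this child carries a fixed proportion of $\nu'$. So the sum of $\nu'(Q)$ over the $n$-cells that meet the hyperplane tends to zero. Now use \eqref{eq:Gamma} and \eqref{eq:h}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pair}}\label{ssec:proof}

Assume that $N=2$ or $K$ is monotone, and that a Gaussian pair exists. Let $h$ and $\nu'$ be given by Proposition \ref{prop:reduction}. We will contradict the following lemma.

\begin{lemma}\label{lem:notouch}
No non-degenerate harmonic function satisfies the hypotheses of Proposition \ref{prop:flat} at any point of its domain.
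\end{lemma}

\begin{proof}
Suppose $u$ does. With $T$ as in that proposition, (N2) gives
\[ c\osc_{T(K)}u\le\sum_{P\in\mathcal R_n}\osc_{T(P)}u\le C\Big(\sum_{P\in\mathcal R_n}\max_P\varphi+\epsilon\ell^n\Big)\osc_{T(K)}u. \]
By Lemma \ref{lem:decay}, this fails if we first take $n$ large and then $\epsilon$ small.
\end{proof}

By (E2), the lemma applies equally to either side of any grid hyperplane.

\begin{proof}[Proof of Theorem \ref{thm:pair} for $N=2$]
The set $K$ is closed and nowhere dense in the plane. So there is a point $(s_1,s_2)\in(0,1/\ell)^2\setminus K$ with $s_i=(k_i\ell-1)\ell^{-n}$ for some integers $k_1,k_2,n$. By symmetry, no corner of the rectangle $R=[s_1,1-s_1]\times[s_2,1-s_2]$ lies in $K$.

The maximum of $h$ on the non-empty set $K\cap R$ is attained at a point $z\in\partial R$, which is not a corner. We may assume $z_1=s_1$. Then $h\le h(z)$ on $K\cap\{x_1\ge s_1\}$ near $z$. The point $z$ lies in an $(n-1)$-cell, on the left side of its last column. That column is full, by the border condition. So $z$ belongs to an $n$-cell in $\{x_1\ge s_1\}$. This contradicts Lemma \ref{lem:notouch}.
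\end{proof}

From now on $K$ is monotone. If $N\ge3$ and the holes are isolated, the edges of a box cannot be hidden in holes. Instead, we first find a blow-up of $h$ that vanishes on the mid-plane of a cell. We then take a maximum over a thin slab about that plane.

For a cell $P$, let $P^+$ be the intersection of $K$ with the open cube that is concentric with the cube of $P$ and three times as large. Thus $P\subset P^+\subset P^*$.

\begin{lemma}\label{lem:compact}
Let $u$ be harmonic and non-degenerate on $U$. Let $P_n$ be cells with $P_n^*\subset U$, and let $z_n\in P_n$. Along a subsequence there is a cell $P$ such that $G_n=T_{P_n}\circ T_P^{-1}$ maps $P^+$ onto $P_n^+$, and
\[ (u\circ G_n-u(z_n))/\osc_{P_n}u \]
converges locally uniformly on $P^+$ to a non-degenerate harmonic function.
\end{lemma}

\begin{proof}
There are finitely many possible patterns of cells around a cell. Pass to a subsequence with a fixed pattern, and let $P$ be its first member. The normalized functions are harmonic on $P^+$, and they are uniformly bounded by (N1). So a further subsequence converges. By (N1), their oscillation on each fixed cell in $P^+$ is bounded below. The inequalities (N1) and (N2) pass to the limit.
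\end{proof}

Put $s=1/(2\ell)$. Let $\Sigma_n$, $n\ge1$, be the set of $n$-cells that meet $\{x_1=s\}$. Since $\ell$ is odd, this hyperplane is the mid-plane of each such cell, and $\#\Sigma_n=\#S_0(\#S_q)^{n-1}$. Let $\sigma$ be the reflection in it. On $K\cap\{x_1\le1/\ell\}$ define the even part $W=(h+h\circ\sigma)/2$. It is harmonic on $K^\circ\cap\{x_1<1/\ell\}$. For $Q\in\Sigma_n$ we have $\e_Q(W)\le\e_Q(h)$ and $\osc_QW\le\osc_Qh$.

\begin{lemma}\label{lem:even}
Let $\zeta\ge0$ be a Lipschitz function of $(x_2,\dots,x_N)$ with compact support in $(0,1)^{N-1}$. Then
\[ e_n:=\int_{\{|x_1-s|\le\ell^{-n}/2\}}\zeta\,d\Gamma(W)\le Cn\ell^{-n}. \]
\end{lemma}

\begin{proof}
Let $n$ be large and $t=\ell^{-n-1}/2$. For $0\le j\le\ell-1$ put
\[ H_j=K\cap\{jt\le|x_1-s|\le(j+1)t\},\qquad b_j=\int_{H_j}\zeta\,d\Gamma(W). \]
The measure $\Gamma(W)$ does not charge the hyperplanes $\{x_1=\text{const}\}$. So $b_0=e_{n+1}$ and $\sum_jb_j=e_n$. Within each cell of $\Sigma_n$, the set $H_j$ consists of halves of the children in the layers $q\pm\lceil j/2\rceil$.

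Fix $j\ge1$. For $i<j$, map each side of $H_i$ outwards by successive reflections in the hyperplanes $|x_1-s|=(i+1)t,\dots,jt$. Each reflection is either in the mid-plane of a child or in a face between two layers. By monotonicity, the image lies in $H_j$. Let $W_j$ be the composition of $W$ with this map on $H_i$ for $i<j$, and let $W_j=W$ elsewhere. Since $W$ is even, $W_j$ is continuous.

We check that $W_j$ has finite energy. Let $u\in\C$, let $\sigma_0$ be the reflection in $\{x_1=\frac12\}$, and put $d=u\circ\sigma_0-u$. Then $d$ vanishes on $\{x_1=\frac12\}$. Approximating $d$ by $(d-\epsilon)^+-(d+\epsilon)^-$ and using locality shows that $d\mathbf 1_{\{x_1>1/2\}}\in\C$. The energy measure of this function does not charge its zero set. So the even extension of $u$ from $\{x_1\le\frac12\}$ belongs to $\C$ and has energy measure $\Gamma(u)$ on that half. Apply this in each $(n+1)$-cell. It follows that $W-W_j$, extended by zero, belongs to $\C$. By \eqref{eq:Gamma}, and because $\zeta$ does not depend on $x_1$,
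\[ \Gamma(W_j)(H_i)\le\Gamma(W)(H_j),\qquad\int_{H_i}\zeta\,d\Gamma(W_j)\le b_j,\qquad i<j. \]

Let $\chi=I_n\zeta$. Then $|\chi-\zeta|\le C\ell^{-n}$, and $\e_Q(\chi)\le C\rho^n\ell^{-2n}$ for every $n$-cell $Q$. Testing the harmonic function $W$ against $\chi(W-W_j)$ and using \eqref{eq:h}, we get
\begin{align*}
\int\chi\,d\Gamma(W,W-W_j)&=-\int(W-W_j)\,d\Gamma(W,\chi)\\
&\le\sum_{Q\in\Sigma_n}(\osc_Qh)\,\e_Q(h)^{1/2}\e_Q(\chi)^{1/2}\le C\ell^{-n}.
\end{align*}
Replacing $\chi$ by $\zeta$ on the left costs at most $C\ell^{-n}$. Since $2\Gamma(W,W-W_j)\ge\Gamma(W)-\Gamma(W_j)$, we obtain
\[ b_0+\dots+b_{j-1}\le jb_j+C\ell^{-n}. \]
By induction on $j$, $b_j\ge b_0-C\ell^{-n}$ for all $j$. Summing gives $\ell^{n+1}e_{n+1}\le\ell^ne_n+C$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:odd}
There is $g\in C(K)$ that is harmonic and non-degenerate on $K^\circ$ and vanishes on $K\cap\{x_1=\frac12\}$.
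\end{lemma}

\begin{proof}
Let $R=[s,1-s]^N$ and $\chi=I_n\mathbf 1_R$, with $n$ large. Let $\mathcal B_n$ be the set of $n$-cells whose cubes meet $\partial R$. Then $\#\mathcal B_n\le C(\#S_q)^n$, and $\chi$ is constant on every other $n$-cell. The interior of $R$ contains a cell, on which $h$ is not constant. Testing $h$ against $\chi h$ gives
\[ c\le\int\chi\,d\Gamma(h)=-\int h\,d\Gamma(h,\chi)\le C(\rho\,\#S_q)^{n/2}\Big(\sum_{Q\in\mathcal B_n}\e_Q(h)\Big)^{1/2}. \]
After composing $h$ with a symmetry of $K$, we therefore have, for infinitely many $n$,
\[ \sum_{Q\in\mathcal B_n\cap\Sigma_n}\e_Q(h)\ge c(\rho\,\#S_q)^{-n}. \]
By Lemma \ref{lem:even}, with $\zeta=1$ on $[s/2,1-s/2]^{N-1}$, the same sum for $W$ is at most $Cn\ell^{-n}$. By Lemma \ref{lem:rho}, $\rho\,\#S_q<\ell$. So along a subsequence there are cells $P_n\in\mathcal B_n\cap\Sigma_n$ with $\e_{P_n}(W)/\e_{P_n}(h)\to0$.

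By Lemma \ref{lem:compact}, a further subsequence of $(h\circ T_{P_n}-h(a_{P_n}))/\osc_{P_n}h$ converges uniformly on $K$. The limit $g$ is harmonic and non-degenerate on $K^\circ$. By \eqref{eq:h}, the even parts of these functions about $\{x_1=\frac12\}$ have energy tending to zero. So the even part of $g$ is constant. Subtract this constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair} for monotone carpets]
Let $g$ be as in Lemma \ref{lem:odd}. The point $y=(\frac12,\frac1\ell,\dots,\frac1\ell)$ lies on an edge of a $1$-cell, so $y\in K^\circ$. Put
\[ L_n=\big\{x\in\R^N:|x_1-\tfrac12|\le\tfrac12\ell^{-n}+\ell^{-n-1}\big\}. \]
Each boundary hyperplane of $L_n$ cuts the $n$-cells that it meets between a layer equal to $S_0$, on the inside, and a layer equal to $S_1$, on the outside. Since $S_1\subset S_0$, the set $K\cap L_n$ is a union of $(n+1)$-cells.

Let $z_n$ maximize $|g(x)|\exp(-\ell^{n/2}|x-y|)$ on $K\cap L_n$. An $n$-cell containing $y$ lies in $L_n$, so by (N1) the maximum is at least $c^n$. As $g$ is bounded, $|z_n-y|\le Cn\ell^{-n/2}\to0$. Passing to a subsequence and changing the sign of $g$ if necessary, we may assume $g(z_n)>0$.

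Let $P_n\subset L_n$ be an $(n+1)$-cell containing $z_n$. For large $n$ we have $P_n^*\subset K^\circ$. The $(n-1)$-cell containing $P_n$ meets $\{x_1=\frac12\}$, where $g=0$. So (N1) gives $g(z_n)\le C\osc_{P_n}g$. By the choice of $z_n$,
\begin{equation}\label{eq:almost}
g-g(z_n)\le C\ell^{-n/2}g(z_n)\le C\ell^{-n/2}\osc_{P_n}g\qquad\text{on }P_n^+\cap L_n.
\end{equation}

Apply Lemma \ref{lem:compact}, and let $u$ be the limit on $P^+$. The slabs $G_n^{-1}(L_n)$ contain $P$, have a fixed width, and are bounded by grid hyperplanes of level $|P|$. So we may assume that they all equal one slab $L$, and that $G_n^{-1}(z_n)\to z\in P$. By \eqref{eq:almost},
\[ u\le0=u(z)\qquad\text{on }P^+\cap L. \]
A non-degenerate harmonic function has no local maximum, so $z\in\partial L$. Also $z$ belongs to the cell $P\subset L$. This contradicts Lemma \ref{lem:notouch}.
\end{proof}

\section{Applications}\label{sec:appl}

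\subsection{The conformal walk dimension}

In \cite{KM23}, the conformal walk dimension is defined as the infimum of all $\beta$ for which some time change satisfies the parabolic Harnack inequality PHI($\beta$) in some quasisymmetric metric.

\begin{corollary}
If $N=2$ or $K$ is monotone, then the conformal walk dimension of Brownian motion on $K$ is not attained.
\end{corollary}

\begin{proof}
By \cite{KM23}, the infimum is $2$, and PHI($2$) implies VD and w-HKE($r^2$). Since the metric is quasisymmetric by definition, Theorem \ref{thm:main} applies whatever the value of $\rho$.
\end{proof}

For the carpets of Theorem \ref{thm:intro} no condition on the metric is needed. In particular, no time change turns them into Harnack-type Dirichlet spaces in the sense of \cite{GS}.

\subsection{Singularity of energy measures}

On the Sierpi\'nski gasket, Kigami's reparametrization makes all energy measures absolutely continuous with respect to the new reference measure. On carpets this is impossible.

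\begin{corollary}
In the setting of Theorem \ref{thm:intro}, suppose that $\theta$ is geodesic. Then all energy measures are singular with respect to the new reference measure $\mu$.
\end{corollary}

\begin{proof}
Kajino and Murugan \cite{KM20} prove singularity on geodesic spaces that satisfy VD and the Poincar\'e and cutoff Sobolev inequalities with scale function $\Psi$, provided that
\[ \liminf_{A\to\infty}\ \liminf_{r\to0}\ A^2\Psi(r/A)/\Psi(r)=0. \]
The two inequalities follow from VD and w-HKE($\Psi$) by \cite[Section 2]{L15}. The displayed condition follows from \eqref{eq:main}.
\end{proof}

\begin{thebibliography}{BBKT10}

\bibitem[AE26]{AE} R. Anttila and S. Eriksson-Bique. Cartesian products of Sierpi\'nski carpets do not attain their conformal dimension. arXiv:2604.19600.

\bibitem[BB99]{BB} M. T. Barlow and R. F. Bass. Brownian motion and harmonic analysis on Sierpinski carpets. \emph{Canad. J. Math.} 51 (1999), 673--744.

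\bibitem[BBKT10]{BBKT} M. T. Barlow, R. F. Bass, T. Kumagai and A. Teplyaev. Uniqueness of Brownian motion on Sierpi\'nski carpets. \emph{J. Eur. Math. Soc.} 12 (2010), 655--701.

\bibitem[BM18]{BM18} M. T. Barlow and M. Murugan. Stability of the elliptic Harnack inequality. \emph{Ann. of Math.} 187 (2018), 777--823.

\bibitem[BM19]{BM19} M. T. Barlow and M. Murugan. Boundary Harnack principle and elliptic Harnack inequality. \emph{J. Math. Soc. Japan} 71 (2019), 383--412.

\bibitem[CS05]{CS} L. Caffarelli and S. Salsa. \emph{A Geometric Approach to Free Boundary Problems}. Amer. Math. Soc., 2005.

\bibitem[Che99]{Che} J. Cheeger. Differentiability of Lipschitz functions on metric measure spaces. \emph{Geom. Funct. Anal.} 9 (1999), 428--517.

\bibitem[FOT11]{FOT} M. Fukushima, Y. Oshima and M. Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. Second edition, de Gruyter, 2011.

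\bibitem[GS11]{GS} P. Gyrya and L. Saloff-Coste. Neumann and Dirichlet heat kernels in inner uniform domains. \emph{Ast\'erisque} 336 (2011).

\bibitem[Hei01]{Hei} J. Heinonen. \emph{Lectures on Analysis on Metric Spaces}. Springer, 2001.

\bibitem[Hin13]{Hin} M. Hino. Upper estimate of martingale dimension for self-similar fractals. \emph{Probab. Theory Related Fields} 156 (2013), 739--793.

\bibitem[Kaj12]{K12} N. Kajino. Heat kernel asymptotics for the measurable Riemannian structure on the Sierpinski gasket. \emph{Potential Anal.} 36 (2012), 67--115.

\bibitem[KM20]{KM20} N. Kajino and M. Murugan. On singularity of energy measures for symmetric diffusions with full off-diagonal heat kernel estimates. \emph{Ann. Probab.} 48 (2020), 2920--2951.

\bibitem[KM23]{KM23} N. Kajino and M. Murugan. On the conformal walk dimension: quasisymmetric uniformization for symmetric diffusions. \emph{Invent. Math.} 231 (2023), 263--405.

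\bibitem[Kig08]{Kig} J. Kigami. Measurable Riemannian geometry on the Sierpinski gasket: the Kusuoka measure and the Gaussian heat kernel estimate. \emph{Math. Ann.} 340 (2008), 781--804.

\bibitem[KZ92]{KZ} S. Kusuoka and X. Y. Zhou. Dirichlet forms on fractals: Poincar\'e constant and resistance. \emph{Probab. Theory Related Fields} 93 (1992), 169--196.

\bibitem[Lie15]{L15} J. Lierl. Scale-invariant boundary Harnack principle on inner uniform domains in fractal-type spaces. \emph{Potential Anal.} 43 (2015), 717--747.

\bibitem[Lie22]{L22} J. Lierl. The Dirichlet heat kernel in inner uniform domains in fractal-type spaces. \emph{Potential Anal.} 57 (2022), 521--543.

\bibitem[Mur20]{Mur} M. Murugan. On the length of chains in a metric space. \emph{J. Funct. Anal.} 279 (2020), 108627.

\bibitem[MS25]{MS} M. Murugan and R. Shimizu. First-order Sobolev spaces, self-similar energies and energy measures on the Sierpi\'nski carpet. \emph{Comm. Pure Appl. Math.} 78 (2025), 1523--1608.

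\end{thebibliography}
\end{document}
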